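\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\II}{\mathcal{I}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Law}{Law}

\title{$L^p$ boundedness of Riesz transforms on manifolds and graphs with a polycyclic group action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Riesz transform is bounded on $L^p$, for all $1<p<\infty$, on every Riemannian manifold and every graph with a proper cocompact action of a virtually polycyclic group. The proof compares the Laplacian with a Schr\"odinger operator whose potential is itself an operator. The result applies to the Cayley graphs of all finitely generated subgroups of $GL_n(\mathbb Z)$ and to the universal covers of all closed Riemannian $3$-manifolds.
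\end{abstract}

\tableofcontents

\section{Introduction}

We study the Riesz transform $\nabla\Delta^{-1/2}$ on spaces with a cocompact discrete group of symmetries. Here $\Delta=\nabla^*\nabla\ge0$. Given a discrete group $\Gamma$, a \emph{$\Gamma$-space} is a connected Riemannian manifold, or a connected locally finite weighted graph, on which $\Gamma$ acts properly and cocompactly, preserving the structure. Regular covers of closed manifolds and Cayley graphs are the basic examples. The problem, raised for general manifolds by Strichartz \cite{Str}, is to find the exponents $p$ for which
\begin{equation}\tag{$R_p$}
\|\nabla f\|_p\lesssim\|\Delta^{1/2}f\|_p,\qquad f\in C_0^\infty(M).
\end{equation}

For $1<p\le2$, Chen, Jiang, Li and Li \cite{CJLL} recently proved $(R_p)$ on all complete manifolds; see \cite{Wang} for graphs. For $p>2$ the inequality can fail \cite{CD1}. Chen, Duong, Li and Yan \cite{CDLY} obtain it from a gradient bound for the heat semigroup, which then has to be verified.

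For $\Gamma$-spaces and $p>2$, two cases were known. If $\Gamma$ is not amenable, there is a spectral gap and the problem is local; see \cite{JKW}. If $\Gamma$ has polynomial growth, $(R_p)$ is due to Alexopoulos \cite{Al2} for Cayley graphs and to Dungey \cite{Du1} for covering manifolds. This leaves the amenable groups of superpolynomial growth, for which there is neither a gap nor doubling. We know of no earlier positive result for any of them, even for $\mathbb Z^2\rtimes_A\mathbb Z$ with $A$ hyperbolic.

The closest results in exponential growth concern invariant operators on some non-unimodular Lie groups of rank one: Hebisch--Steger \cite{HS} for $p\le2$, then Martini \cite{Ma}, Martini--Plewa \cite{MP} and Liu--Martini \cite{LM} for all $p$. These groups have no lattices.

Our main result settles the problem for polycyclic groups.

\begin{thm}\label{main}
Let $\Gamma$ be virtually polycyclic and let $M$ be a $\Gamma$-space. Then for every $1<p<\infty$,
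\begin{equation}\label{equiv}
\|\nabla f\|_p\simeq\|\Delta^{1/2}f\|_p,\qquad f\in C_0^\infty(M).
\end{equation}
\end{thm}

A few comments on this statement:
\begin{itemize}
\item[1.] The invariant metric, or the generating set and its weights, are arbitrary. The constants depend on them and on $p$.
\item[2.] Nothing is assumed about the eigenvalues of $\Gamma$ acting on its abelian sections. They may lie on the unit circle without being roots of unity.
\item[3.] We make no claim about endpoints, or about amenable groups which are not virtually polycyclic.
\end{itemize}

In several classical families every group is either virtually polycyclic or non-amenable. For these families we get a complete answer.

\begin{cor}\label{cor1}
Let $\Gamma$ be a subgroup of $GL_n(\mathbb Z)$, or a discrete subgroup of a connected Lie group. Then \eqref{equiv} holds on every $\Gamma$-space for all $1<p<\infty$.
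\end{cor}
\begin{proof}
The non-amenable case is Proposition \ref{gap}. An amenable subgroup of $GL_n(\mathbb Z)$ is virtually solvable \cite{Ti}, hence virtually polycyclic by Mal'cev's theorem \cite{Se}. An amenable discrete subgroup of a connected Lie group is also virtually polycyclic \cite{Mi}.
\end{proof}

\begin{cor}\label{cor2}
On the universal cover of any closed Riemannian $3$-manifold, \eqref{equiv} holds for all $1<p<\infty$.
\end{cor}
\begin{proof}
By geometrization, the fundamental group is virtually polycyclic or contains a non-abelian free group \cite{AFW}. Apply Theorem \ref{main} or Proposition \ref{gap}.
\end{proof}

The starting point is the method of Badr and Ben Ali \cite{BB} for $-\Delta+V$, which follows Shen \cite{Sh} and Auscher--Ben Ali \cite{AB}. A Fefferman--Phong inequality separates the scales at which the potential is felt from those at which the operator resembles the free Laplacian. It yields decay estimates, and complex interpolation carries estimates to exponents $p>2$. We apply this scheme to an operator $H=L+V$ on a solvable Lie group attached to $\Gamma$. Here $L$ is the Laplacian of a nilpotent subgroup, and the potential $V$ is the Laplacian of the exponentially distorted directions. The use of an operator-valued potential together with vector-valued bounds comes from \cite{Ma,MP}.

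The proof combines:
\begin{itemize}
\item a Fefferman--Phong inequality for $V$, based on the exponential distortion studied by Guivarc'h \cite{Gu} and Osin \cite{Os};
\item the splitting of a Brownian path at its maximum, as in the Wiener--Hopf factorization, which here replaces subharmonicity;
\item complex interpolation;
\item harmonic coordinates and a two-scale expansion, in the spirit of Avellaneda--Lin \cite{AL}, Alexopoulos \cite{Al1} and Kotani--Sunada \cite{KS}.
\end{itemize}
On $M$ itself we use no pointwise heat kernel bounds and no Calder\'on--Zygmund theory at large scales. The error in the two-scale expansion gains a power of the scale, and this lets us absorb the unknown gradient bound.

Section 2 collects known facts. Section 3 defines $H$ and states the auxiliary Theorem \ref{model}. Section 4 contains the tools, Section 5 the decay estimate, and Section 6 the proof of Theorem \ref{model}. Theorem \ref{main} is proved in Section 7. Section 8 treats spaces with a spectral gap.

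\section{Preliminaries}

\subsection{Manifolds and graphs}
On a graph with symmetric edge weights $c_{xy}>0$, the measure is $m(x)=\sum_yc_{xy}$, and
\[
\Delta f(x)=\sum_y\frac{c_{xy}}{m(x)}(f(x)-f(y)),\qquad
|\nabla f|^2(x)=\sum_y\frac{c_{xy}}{2m(x)}|f(x)-f(y)|^2 .
\]
In this case $C_0^\infty$ means finitely supported. On any $\Gamma$-space put $R_t=(1+t^2\Delta)^{-1}$. We use two estimates:
\begin{align}
\|\nabla f\|_p&\lesssim\|(1+\Delta)^{1/2}f\|_p, &&1<p<\infty,\label{local}\\
\|\nabla R_t\|_{q\to q}&\lesssim t^{-1}, &&1<q\le2.\label{smallq}
\end{align}
The first is trivial on graphs. On manifolds it is Bakry's theorem \cite{Ba}, since the Ricci curvature is bounded. The second follows from $\|\nabla f\|_q^2\lesssim\|f\|_q\|\Delta f\|_q$, proved in \cite{CD2} for manifolds and in \cite{Du2} for graphs.

\subsection{Vector-valued bounds}
For a family $\mathcal F$ of operators, let $\RR_p(\mathcal F)$ be the best constant in
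\[
\Big\|\Big(\sum_k|T_kf_k|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_p,\qquad T_k\in\mathcal F .
\]
We call $\mathcal F$ \emph{tame} if $\RR_p(\mathcal F)<\infty$ for all $1<p<\infty$. Tameness is preserved by sums, products, averages and domination by positive operators. Complex interpolation gives
\begin{equation}\label{interp}
\RR_p(\mathcal F)\le\RR_q(\mathcal F)^{1-\theta}\sup_{T\in\mathcal F}\|T\|_{2\to2}^{\theta},\qquad \frac1p=\frac{1-\theta}q+\frac\theta2 .
\end{equation}

\begin{lem}\label{calc}
Let $(e^{-rA})_{r>0}$ be a symmetric Markov semigroup.
\begin{itemize}
\item[1.] The family $\{e^{-rA}\}$ is tame. So is $\{n^{-1}\sum_{j<n}S^j:n\ge1\}$, for any positive contraction $S$ of $L^1$ and $L^\infty$.
\item[2.] Let $A$ be injective and $1<p<\infty$. There is $\omega<\pi/2$ such that the operators $m(A)$, with $m$ holomorphic and bounded by $1$ on $\{|\arg z|<\omega\}$, form a family with $\RR_p<\infty$. If $|m(z)|\lesssim\min(|z|,|z|^{-1})^{1/2}$ on this sector, then $\|(\sum_k|m(2^kA)f|^2)^{1/2}\|_p\lesssim\|f\|_p$.
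\end{itemize}
\end{lem}
\begin{proof}
For point 1 and $p>2$, use $|Tf|^2\le T|f|^2$ and the maximal theorems of Stein \cite{St} and Dunford--Schwartz \cite{DS} for the adjoints. The case $p<2$ follows by duality. Point 2 is Cowling's theorem \cite{Co} combined with \cite[Theorem 5.3]{KW} and Khintchine's inequality.
\end{proof}

\subsection{Lie groups}
Let $G$ be a connected Lie group with a right Haar measure. We identify a finite measure $\mu$ with the operator $f\mapsto\int f(\cdot\,g)\,d\mu(g)$. Composition is then convolution, and the adjoint of a real measure $\mu$ is its image $\check\mu$ under inversion. We write $\|\mu\|$ for the total variation, which bounds all the $L^p$ operator norms. Elements of the Lie algebra act as left-invariant vector fields.

Let $A=-\sum X_j^2$, where the $X_j$ span the Lie algebra. Then $De^{-A}$ is a finite measure for every left-invariant differential operator $D$ \cite{Ro}. Suppose now that the group is simply connected and nilpotent, with Riemannian distance $d$. We have \cite{VSC}, for $r\le s^2$ and $s,\lambda\ge1$,
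\begin{equation}\label{nil1}
\|X_{j_1}\cdots X_{j_k}e^{-s^2A}\|\lesssim s^{-k},\qquad
e^{-rA}\{n:d(e,n)>\lambda s\}\le Ce^{-c\lambda^2},
\end{equation}
and $\|\log n\|$ is bounded by a polynomial in $d(e,n)$. Moreover \cite{ERS}, for $1<p<\infty$,
\begin{equation}\label{nil2}
\|X_jf\|_p\lesssim\|A^{1/2}f\|_p,\qquad\|X_jX_kf\|_p\lesssim\|Af\|_p .
\end{equation}

A simply connected solvable Lie group is \emph{triangular} if all the maps $\ad X$ have real eigenvalues. The next statement is classical; the construction goes back to \cite{AG}.

\begin{prop}\label{hull}
Every virtually polycyclic group has a torsion-free subgroup of finite index which is a cocompact lattice in $G\rtimes\T$. Here $G$ is triangular and unimodular, and $\T$ is a compact group acting on $G$ by automorphisms.
\end{prop}
\begin{proof}
Some torsion-free subgroup of finite index is a cocompact lattice in a simply connected solvable group $S$ \cite[Theorems 4.28 and 3.1]{Ra}. Decompose $\mathfrak s_{\mathbb C}=\bigoplus\mathfrak s_\lambda$ under a Cartan subalgebra. By Lie's theorem, the roots $\lambda$ extend to linear forms on $\mathfrak s$ vanishing on $[\mathfrak s,\mathfrak s]$.

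Let $\tau(X)$ act on $\mathfrak s_\lambda$ by $i\operatorname{Im}\lambda(X)$. These commuting derivations integrate to a homomorphism $\tau$ from $S$ to a torus $\T\subset\operatorname{Aut}(S)$, which acts trivially on $S/[S,S]$. Let $G$ be the kernel of the homomorphism $(s,k)\mapsto\tau(s)k$ on $S\rtimes\T$. Then $S\rtimes\T=G\rtimes\T$, and $G$ is diffeomorphic to $S$. The weights of $G$ are the $\operatorname{Re}\lambda$, so $G$ is triangular. It is unimodular because it is a closed normal subgroup of a group with a lattice.
\end{proof}

\section{Definition of the Schr\"odinger operator}

In Sections 3 to 6, $G\ne\{e\}$ is a unimodular triangular group with a left-invariant metric, and $|g|=d(e,g)$. Since right translations are isometries of $L^p(G)$,
\begin{equation}\label{pseudo}
\|F-\mu F\|_p\le\|\nabla F\|_p\int|g|\,d\mu(g)
\end{equation}
for every probability measure $\mu$.

Choose $X_0\in\g$ on which no non-zero weight of the adjoint representation vanishes. Let $\g=\bigoplus_\lambda\g_\lambda$ be the decomposition into generalized eigenspaces of $\ad X_0$. Then $\q=\g_0$ is a nilpotent subalgebra. The subalgebra $\e$ generated by the $\g_\lambda$, $\lambda\ne0$, is an ideal contained in $[\g,\g]$, and $\g=\q+\e$. The corresponding closed subgroups $Q$ and $E$ are nilpotent, and so is $G/E$.

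Fix ideals $\e=\e_0\supset\dots\supset\e_\ell=0$ of $\g$, each of codimension one in the preceding one, with groups $E_i$. Pick $Z_i\in\e_i\setminus\e_{i+1}$. There are homomorphisms $\alpha_i:G\to\R$ such that
\[
\operatorname{Ad}(g)Z_i=e^{\alpha_i(g)}Z_i\mod\e_{i+1}.
\]
Let $(Y_j)$ be any basis of $\q$, and put
\[
L=-\sum_jY_j^2,\qquad V_i=-\sum_{k\ge i}Z_k^2,\qquad V=V_0,\qquad H=L+V .
\]
For the group Sol, a partial Fourier transform turns $H$ into $-\partial_u^2+\xi^2e^{2u}+\zeta^2e^{-2u}$. These potentials are not doubling, so the theorems of \cite{AB,BB} do not apply to them.

We write $P_r=e^{-rH}$ and $P_r^L=e^{-rL}$. The measure $P_r$ is the law of $g_r$, where $(g_r)$ is the diffusion generated by $-H$ and started at $e$. The cut-offs adapted to the potential are
\[
\Pi_s^i=\exp(-e^{2s}V_i),\qquad\Theta_s^i=1-\Pi_s^i,\qquad s\in\R,
\]
with $\Pi^\ell_s=1$. All these families are tame. The estimates \eqref{nil2} hold for $L$ and the $Y_j$ on $L^p(G)$, by integration over the cosets of $Q$.

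We need the following facts about $H$. The results quoted in the introduction do not cover these groups, so we give a proof.

\begin{thm}\label{model}
Let $1<p<\infty$.
\begin{itemize}
\item[1.] For $k\ge2$ and $X_1,\dots,X_k\in\g$, there is $\delta>0$ such that
\[
\|X_1\cdots X_kP_{t^2}\|_{p\to p}\lesssim t^{-1-\delta},\qquad t\ge1 .
\]
\item[2.] We have $\|\nabla P_1F\|_p\lesssim\|H^{1/2}F\|_p$ on the $L^p$ domain of $H^{1/2}$.
\end{itemize}
\end{thm}

\section{Principal tools}

\subsection{A Fefferman--Phong inequality}
By the theorems of Ado and Lie, $G$ has a representation $\varrho$ by complex upper triangular $N\times N$ matrices which is faithful on $\g$. It is unipotent on $E$. Hence
\begin{equation}\label{dist1}
\|\log n\|\lesssim\|\varrho(n)\|^N\le e^{C|n|},\qquad n\in E.
\end{equation}
Conversely, as in \cite{Gu,Os},
\begin{equation}\label{dist2}
|n|\lesssim\log(2+\|\log n\|),\qquad n\in E.
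\end{equation}
Let us recall why. For $X\in\g_\lambda$ with $\lambda\neq0$, write
\[
\exp X=\exp(uX_0)\exp(e^{-u\ad X_0}X)\exp(-uX_0).
\]
The middle factor is bounded for some $|u|\lesssim\log(2+\|X\|)$. Next, every $n\in E$ is a product of boundedly many such elements, with $\|X\|$ polynomially bounded in $\|\log n\|$. This is seen by descending the lower central series of $E$ and replacing iterated brackets by group commutators.

We say that a family of measures has \emph{size} $s\ge1$ if, with uniform constants,
\[
\|\mu\|\le C,\qquad|\mu|\{|g|>\lambda s\}\le Ce^{-c\lambda}\quad(\lambda\ge1).
\]
Finite sums, products and adjoints of measures of size $s$ have size $s$. Replacing $s$ by a fixed multiple changes only the constants.

\begin{lem}\label{size}
For $r\le s^2$ and $u\le s$, the measures $P_r$, $P^L_r$ and $\Pi_u^i$ have size $s$.
\end{lem}
\begin{proof}
By \eqref{nil1}, $\int\|\log n\|\,d\Pi_u^i\le Ce^{Cs}$. The claim for $\Pi^i_u$ follows from \eqref{dist2} and Markov's inequality.

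Let $\bar g$ be the image of $g$ in $G/E$. Choose $g'\in gE$ with $|g'|\le|\bar g|+1$, and apply \eqref{dist2} and the first inequality of \eqref{dist1} to $g'^{-1}g$. This gives
\[
|g|\lesssim1+|\bar g|+\log^+\|\varrho(g)\| .
\]
The tail of $|\bar g_r|$ is controlled by \eqref{nil1}.

Write $g_r=\xi_1\cdots\xi_m$, with $m=\lceil r\rceil$ increments over time intervals of length at most $1$. Split each $\varrho(\xi_l)$ into its diagonal part and its strictly triangular part $U_l$, and expand the product. The terms with $N$ or more factors $U_l$ vanish. The logarithms of the moduli of the diagonal entries of $\varrho(g_u)$ are real Brownian motions, possibly zero. If $b$ is their largest absolute value for $u\le r$, then
\[
\|\varrho(g_r)\|\le N\big(m\,e^{2b}(1+\max_l\|U_l\|)\big)^N .
\]
We have $\mathbb P(b>\lambda s)\le Ce^{-c\lambda^2}$. Also $\mathbb E\|U_l\|\le C$, because $\varrho(g_u)$ solves a linear stochastic equation. Thus $\mathbb P(\max_l\|U_l\|>e^{\lambda s})\le Cs^2e^{-\lambda s}$. This proves the claim for $P_r$, and the same argument applies to $P_r^L$.
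\end{proof}

The next inequality plays the role of the Fefferman--Phong inequality of \cite{BB}. A potential as small as $e^{-2s}$ is already felt at scale $s$.

\begin{lem}\label{FP}
For $s\ge1$ and $F$ in the form domain of $H$,
\[
\|L^{1/2}F\|_2^2+\|V^{1/2}F\|_2^2\ge\frac c{s^2}\,\big\|(1-e^{-e^{2s}V_i})F\big\|_2^2 .
\]
In particular $\|\Theta_s^iP_{t^2}\|_{2\to2}\lesssim s/t$.
\end{lem}
\begin{proof}
The left side is comparable to $\|\nabla F\|_2^2$. Apply \eqref{pseudo} to $\Pi_s^i$, which has size $s$.
\end{proof}

\subsection{Passing to a quotient}
\begin{lem}\label{quot}
Let $\mu$ be a real measure of size $s$, let $\bar\mu$ be its image on $G/E_i$, and let $K\ge1$. Then
\begin{align}
\|\mu\Pi^i_{Ks}\|&\le\|\bar\mu\|+Ce^{-cK},\label{q1}\\
\|\mu\Pi^i_{K^2s}\|_{2\to2}&\le\|\bar\mu\,\check{\bar\mu}\|^{1/2}+Ce^{-cK}.\label{q2}
\end{align}
\end{lem}
\begin{proof}
Let $B=\{|g|\le c_0Ks\}$, with $c_0$ small. Up to an error $Ce^{-cK}$, we may replace $\mu$ by its restriction to $B$. Choose a Borel map $\kappa:B\to B$ such that $\kappa(g)\in gE_i$ and $\kappa(g)$ depends only on the coset $gE_i$. Then $\|\kappa_*\mu\|=\|\bar\mu\|$. For $g\in B$ and $n=\kappa(g)^{-1}g$, \eqref{nil1} and \eqref{dist1} give
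\[
\|(\delta_g-\delta_{\kappa(g)})\Pi^i_{Ks}\|\lesssim e^{-Ks}\|\log n\|\lesssim e^{-Ks/2}.
\]
This proves \eqref{q1}.

The measure $\mu-\Pi^i_{Ks}\mu$ has size $Ks$ and zero image. By \eqref{q1},
\[
\|\mu\Pi^i_{K^2s}\|_{2\to2}\le\|\Pi^i_{Ks}\mu\|_{2\to2}+Ce^{-cK}.
\]
Finally $\|\Pi^i_{Ks}\mu\|_{2\to2}^2\le\|\mu\check\mu\Pi^i_{Ks}\|$, and we use \eqref{q1} once more.
\end{proof}

\subsection{Estimates for the killed diffusion}
Let $\alpha:G\to\R$ be a non-zero homomorphism. Then $\alpha(g_r)$ is a non-degenerate Brownian motion. Let $\tau_h$ be the first time at which it equals the integer $h\geq0$. For $h,t\ge1$ put
\[
A_t=\frac1{t^2}\int_0^{t^2}P_r\,dr,\qquad
\KK=\frac1{t^2}\int_0^{t^2}\Law(g_r;\,r<\tau_h)\,dr\le A_t .
\]
Since $\mathbb P(\tau_h>r)\lesssim h/\sqrt r$, we have $\|\KK\|\lesssim h/t$. We need nearly the same gain in the vector-valued setting.

\begin{lem}\label{killed}
There is a tame family $\mathcal S$ of positive operators with the following property. For $K\ge1$ we can write $\KK=\KK'+\KK''$, with $\KK',\KK''\ge0$,
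\[
\|\KK''\|\le e^{-cK^2},\qquad\KK'\le C\,\frac{h(Kt+h)}{t^2}\,S\quad\text{for some }S\in\mathcal S .
\]
\end{lem}
\begin{proof}
Let $n=\lceil Kt\rceil$. Let $\KK''$ be the restriction of $\KK$ to $\{\alpha<-n\}$; its mass is a Gaussian tail. Put
\[
\nu=\Law(g_{\tau_1}),\qquad U_k=\int_0^\infty\Law\big(g_r;\,r<\tau_1,\ \alpha(g_r)\ge-k\big)\,dr .
\]
The measure $U_1$ is finite. The strong Markov property at the times $\tau_j$ gives
\[
\KK'\le t^{-2}\sum_{j<h}\nu^jU_{n+h}.
\]

For fixed $r$, the reversed path $\hat g_u=g_r^{-1}g_{r-u}$, $0\le u\le r$, has the same law as $(g_u)$, and $\hat g_r=g_r^{-1}$. On the event defining $U_k$,
\[
\max_{u\le r}\alpha(\hat g_u)<1+\alpha(\hat g_r)\le k+1 .
\]
Let $l\in\{0,\dots,k\}$ be the integer part of this maximum. Then $\hat\tau_l\le r<\hat\tau_{l+1}$ and $\alpha(\hat g_r)>l-1$. The strong Markov property for $\hat g$ gives $\check U_k\le\sum_{l\le k}\nu^lU_1$. Therefore
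\[
\KK'\le\frac1{t^2}\Big(\sum_{j<h}\nu^j\Big)\,\check U_1\,\Big(\sum_{l\le n+h}\check\nu^{\,l}\Big).
\]
The measures $\nu$ and $U_1$ do not depend on $h$, $t$ or $K$. We conclude by point 1 of Lemma \ref{calc}.
\end{proof}

\section{Complex interpolation}

Fix $1<p<\infty$ and put $B_t=A_tP_{t^2}$. We first treat one quotient $E_i/E_{i+1}$.

\begin{prop}\label{step}
There are $\delta_0,\eta_0\in(0,1/2)$ such that for $0<\eta\le\eta_0$, $a\ge2$, $K=a^\eta$ and $0\le i<\ell$,
\[
\RR_p\big\{\Theta_s^iB_{as}\Pi^{i+1}_{K^2as}:s\ge1\big\}\le C_\eta\,a^{-1-\delta_0}.
\]
\end{prop}
\begin{proof}
Write $t=as$, $h=\lceil2Ks\rceil$, $\Pi=\Pi^{i+1}_{K^2t}$ and $T=\Theta^i_sB_t\Pi$. Call a family \emph{negligible} if its $L^2$ operator norms are $O(a^{-k})$ for every $k$, uniformly in $s$. We write $\equiv$ for equality up to a negligible family. By \eqref{interp}, a negligible family which is tame uniformly in $a$ has $\RR_q=O(a^{-k})$ for all $q$ and $k$. By \eqref{q1}, $\mu\Pi$ is negligible whenever $\mu$ has size $t$ and its image on $G/E_{i+1}$ has total variation $O(e^{-K})$.

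The image $\omega_u$ of $\Pi_u^i$ on $G/E_{i+1}$ is the centered Gaussian of variance $2e^{2u}$ on the line $E_i/E_{i+1}$. On this quotient, with $\alpha=\alpha_i$,
\begin{equation}\label{gauss}
\delta_g\,\omega_u=\omega_{u+\alpha(g)}\,\delta_g,\qquad
\|(1-\omega_u)\omega_v\|\lesssim e^{u-v},\qquad
\|(1-\omega_u)\bar P_1\|\lesssim e^u .
\end{equation}

\emph{Case 1: $\alpha=0$.} Each $\omega_u$ commutes with all measures, and $\|(1-\omega_s)\omega_h\|\lesssim e^{-K}$. Hence for every fixed $m$,
\[
T\equiv\Theta_s^i\,(\Theta_h^iP_{t^2/m})^m\,A_t\Pi .
\]
By Lemma \ref{FP}, the right side has $L^2$ norm $O((K/a)^m)$. So $T$ is negligible and tame, and we are done.

\emph{Case 2: $\alpha\ne0$.} By the strong Markov property at $\tau_h$, the measure $(A_t-\KK)P_{t^2}$ is a mixture, of total mass at most $1$, of measures $\delta_gP_r$ with $\alpha(g)=h$ and $r\ge1$. For these, \eqref{gauss} gives $\|(1-\omega_s)\delta_g\bar P_r\|\lesssim e^{s-h}\le e^{-K}$. Therefore
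\[
T\equiv\Theta_s^i\KK P_{t^2}\Pi .
\]
Both sides are tame. By Lemma \ref{killed},
\begin{equation}\label{Rq}
\RR_q\{T\}\lesssim K^2/a,\qquad 1<q<\infty .
\end{equation}

We now improve this on $L^2$. Since $\|\Theta^i_{-h}P_1\|\lesssim e^{-h}$, we have $T\equiv\Pi^i_{-h}T\equiv\mu\Pi$, where $\mu=\Pi^i_{-h}\Theta^i_s\KK P_{t^2}$. Put $\beta=\omega_{-h}(1-\omega_s)$ and $\Xi=\KK P_{2t^2}\check\KK$, so that $\bar\mu\check{\bar\mu}=\beta\,\bar\Xi\,\beta$. If $u=\alpha(g)$, then
\[
\beta\,\delta_g\,\beta=\omega_{-h}(1-\omega_s)\,\omega_{u-h}(1-\omega_{u+s})\,\delta_g .
\]
By \eqref{gauss}, this has total variation $O(e^{s-2h})$ when $|u|\ge3h$. Under $P_{2t^2}$, the variable $\alpha$ has density at most $C/t$. So
\[
\Xi\{|\alpha|<3h\}\lesssim\|\KK\|^2\,h/t\lesssim(h/t)^3 .
\]
Now \eqref{q2} yields $\|T\|_{2\to2}\lesssim(K/a)^{3/2}$.

Choose $\theta\in(0,1)$ and $q\in(1,\infty)$ as in \eqref{interp}. With \eqref{Rq} we get $\RR_p\{T\}\lesssim K^2a^{-1-\theta/2}$. Take $\delta_0=\theta/4$ and $\eta_0=\theta/8$.
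\end{proof}

\begin{prop}\label{decay}
There is $\delta>0$ such that for all $\Lambda\ge1$,
\begin{align}
\RR_p\{\Theta_s^0P_{t^2}:s\ge1,\ t\ge\Lambda s\}&\lesssim\Lambda^{-1-\delta},\label{d1}\\
\RR_p\{(1-P^L_{s^2})P_{t^2}:s\ge1,\ t\ge\Lambda s\}&\lesssim\Lambda^{-1-\delta}.\label{d2}
\end{align}
\end{prop}
\begin{proof}
Let $\theta_i(\Lambda)$ be the left side of \eqref{d1} with $\Theta_s^i$ in place of $\Theta_s^0$. It is bounded and non-increasing, and $\theta_\ell=0$. We show by descending induction on $i$ that $\theta_i(\Lambda)\lesssim\Lambda^{-b}$ for every $0<b<1+\delta_0$.

Fix $b<b'<1+\delta_0$. Choose $\eta\le\eta_0$ and $\kappa>0$ such that
\[
b(1+3\eta)<1+\delta_0,\qquad b'\big(1-\kappa(1+3\eta)\big)\ge b .
\]
For large $\Lambda$, put $a=\Lambda^\kappa$, $K=a^\eta$ and $\Lambda'=\Lambda/(2K^3a)$.

Let $t\ge\Lambda s$. The operator $B_{as}$ equals $m(a^2s^2H)$, where $m(z)=e^{-z}(1-e^{-z})/z$. Since $t\ge2as$, the function $e^{-t^2z/2}/m(a^2s^2z)$ is uniformly bounded on each sector of angle less than $\pi/2$. By Lemma \ref{calc}, $P_{t^2}=B_{as}P_{t^2/2}\Phi$, where the operators $\Phi$ form a tame family. With $\sigma=K^2as$ we obtain
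\[
\Theta^i_sP_{t^2}=\Theta_s^iB_{as}\Big(\Theta^{i+1}_\sigma+\Pi^{i+1}_\sigma\Theta^i_{K\sigma}+\Pi^{i+1}_\sigma\Pi^i_{K\sigma}\Big)P_{t^2/2}\Phi .
\]
For the second term we use Proposition \ref{step}. The third term is negligible by \eqref{q1}, because $\Theta_s^iB_{as}\Pi_\sigma^{i+1}$ has size $\sigma$ and zero image on $G/E_i$. Hence, for every $k$,
\[
\theta_i(\Lambda)\le C\theta_{i+1}(\Lambda')+Ca^{-1-\delta_0}\theta_i(\Lambda')+C_ka^{-k}.
\]
The induction hypothesis with exponent $b'$ and the choice of $\eta$ and $\kappa$ give
\[
\Lambda^b\theta_i(\Lambda)\le C+C\Lambda^{-c}\,(\Lambda')^b\theta_i(\Lambda').
\]
Since $1\le\Lambda'\le\Lambda$ for large $\Lambda$, the function $\Lambda^b\theta_i(\Lambda)$ is bounded. This proves \eqref{d1}.

For \eqref{d2}, take $K=\Lambda^\eta$ and write
\[
(1-P^L_{s^2})P_{t^2}=(1-P_{s^2})P_{t^2}+(P_{s^2}-P^L_{s^2})(\Theta^0_{Ks}+\Pi^0_{Ks})P_{t^2}.
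\]
The first term has $\RR_p\lesssim\Lambda^{-2}$ by Lemma \ref{calc}. The term with $\Theta^0_{Ks}$ has $\RR_p\lesssim(K/\Lambda)^{1+\delta}$ by \eqref{d1}. The measures $P_{s^2}$ and $P^L_{s^2}$ have the same image on $G/E$. So the last term has $\RR_p\lesssim e^{-cK}$, by \eqref{q1} and \eqref{interp}. Take $\eta$ small and decrease $\delta$.
\end{proof}

\section{Proof of Theorem \ref{model}}

\emph{Point 1.} Let $F=P_{t^2}f$, with $t\ge1$ and $\|f\|_p=1$. All left-invariant derivatives of $F$ are bounded in $L^p$, uniformly in $t$. Call such a derivative \emph{small} if its norm is $O(t^{-1-\delta})$ for some $\delta>0$. Each $X\in\g$ generates a group of isometries of $L^p$, so the Landau--Kolmogorov inequality holds:
\begin{equation}\label{LK}
\|Xw\|_p\le C_m\|w\|_p^{1-1/m}\|X^mw\|_p^{1/m}.
\end{equation}
Taking $m$ large, we see that derivatives of small functions are small.

Let $Z\in\e$ and $s=t^\eta$. By \eqref{nil1}, $\|Z\Pi_s^0F\|_p\lesssim e^{-s}$ and $\|Z^m\Theta^0_sF\|_p\lesssim1$. By \eqref{d1}, $\|\Theta_s^0F\|_p\lesssim t^{-(1-\eta)(1+\delta)}$. Apply \eqref{LK} to $w=\Theta^0_sF$, with $\eta$ small and $m$ large. It follows that $ZF$ is small.

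Then $VF$ is small. Since $\|HF\|_p\lesssim t^{-2}$, so is $LF$. By \eqref{nil2}, $YY'F$ is small for $Y,Y'\in\q$. Finally $ZYF=YZF+[Z,Y]F$ is small, because $[Z,Y]\in\e$. As $\g=\q+\e$, point 1 follows.

\medskip
\emph{Point 2.} Let $f=H^{1/2}F$, and let $s,t$ run over $\{2^{k/2}:k\ge0\}$. Put $f_t=m(t^2H)f$, with $m(z)=z^{-1/2}(1-e^{-z})$. Since $P_rF\to0$ as $r\to\infty$,
\[
P_1F=\sum_t(P_{t^2}-P_{2t^2})F=\sum_tt\,P_{t^2}f_t .
\]
By Lemma \ref{calc}, $\|(\sum_t|f_t|^2)^{1/2}\|_p\lesssim\|f\|_p$. It suffices to bound $\|\nabla S\|_p$ uniformly over the partial sums $S$ of this series.

Point 1 gives $\|ZS\|_p+\|LS\|_p\lesssim\|f\|_p$ for $Z\in\e\subset[\g,\g]$. By \eqref{nil2}, it remains to estimate $L^{1/2}S$. We have $\|L^{1/2}(1-P_1^L)S\|_p\lesssim\|LS\|_p$, and
\[
L^{1/2}P^L_1S=\sum_s\big(sL^{1/2}P^L_{s^2}\big)\,s^{-1}(1-P^L_{s^2})S .
\]
Use duality and the square function estimate for $L$ on $L^{p'}$. Then group the terms of $S$ according to the ratio $t/s=2^{j/2}$, using tameness for $j\le0$ and \eqref{d2} for $j>0$. We get
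\begin{align*}
\|L^{1/2}P_1^LS\|_p&\lesssim\Big\|\Big(\sum_s|s^{-1}(1-P^L_{s^2})S|^2\Big)^{1/2}\Big\|_p\\
&\lesssim\Big(\sum_{j\le0}2^{j/2}+\sum_{j>0}2^{-j\delta/2}\Big)\|f\|_p .
\end{align*}
This finishes the proof.\qed

\section{Proof of Theorem \ref{main}}

Finite groups are treated in Section 8, so let $\Gamma$ be infinite. We replace it by the subgroup of Proposition \ref{hull}. Then $\Gamma$ acts freely on $M$. It also acts freely, properly and cocompactly on $G$, by maps $y\mapsto y_\gamma\,\tau_\gamma(y)$ with $y_\gamma\in G$ and $\tau_\gamma\in\T$. We give $G$ a $\T$-invariant left-invariant metric, so that this action is isometric. We multiply the measures by constants so that $\Gamma\backslash M$ and $\Gamma\backslash G$ have mass $1$. Functions are real-valued in this section.

Fix non-negative $\phi\in C_0^\infty(M)$ and $\psi\in C_0^\infty(G)$ whose translates $\phi_\gamma$ and $\psi_\gamma$ are partitions of unity. Both have integral $1$. The operators
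\[
Jf=\sum_\gamma\langle f,\phi_\gamma\rangle\psi_\gamma,\qquad Iu=\sum_\gamma\langle u,\psi_\gamma\rangle\phi_\gamma
\]
are adjoint to each other and bounded on every $L^q$. The Poincar\'e inequality on one fixed bounded connected domain and its translates gives
\begin{equation}\label{IJ}
\|\nabla Jf\|_q+\|f-IJf\|_q\lesssim\|\nabla f\|_q .
\end{equation}

\subsection{Harmonic coordinates}
Let $\chi:G\to W=G/[G,G]$ be the projection. The space $W$ is a vector space, on which $\Gamma$ acts by $\gamma w=\chi(y_\gamma)+\tau_\gamma w$. The linear parts are orthogonal for a suitable inner product.

There is a harmonic equivariant map $\Psi:M\to W$. Indeed, $\Psi_0=\sum_\gamma\phi_\gamma\,\chi(y_\gamma)$ is equivariant. So $\Delta\Psi_0$ is a section of a flat orthogonal bundle over the compact space $\Gamma\backslash M$. It is orthogonal to the parallel sections, which form the kernel of $\Delta$. Hence it is the Laplacian of a section, which we subtract from $\Psi_0$.

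For $\xi,\zeta\in W^*$ put
\[
\fa_0(\xi,\zeta)=\int_M\phi\;\nabla(\xi\Psi)\cdot\nabla(\zeta\Psi).
\]
Let $\fa$ be the average of $\fa_0(\xi\tau,\zeta\tau)$ over the closure of $\{\tau_\gamma\}$. If $\fa(\xi,\xi)=0$, then $\xi\Psi$ is constant, so $\xi(\chi(y_\gamma))=0$ for all $\gamma$. By cocompactness, $\xi=0$. Thus $\fa$ is positive definite.

We can therefore choose the basis $(Y_j)$ of $\q$ so that, with $d=\dim W$,
\[
\fa(\xi,\zeta)=\sum_{j\le d}\xi(\chi_*Y_j)\,\zeta(\chi_*Y_j),\qquad Y_j\in[\g,\g]\ \text{ for }j>d .
\]
This fixes the operator $H$.

For a smooth function $u$ on $G$, define $Du(y)\in W^*$ by $Du(y)(\chi_*Y_j)=Y_ju(y)$ for $j\le d$. Put $|\nabla^2u|=\sum|XX'u|$, the sum being over a basis of $\g$. Let $u^*(\gamma)$ be the supremum of $|\nabla^2u|$ over the ball $B(y_\gamma,r_0)$, where $r_0$ is a large constant, and put
\[
[u]_p=\|u^*\|_{\ell^p(\Gamma)},\qquad\|u\|_{(p)}=\|\nabla u\|_p+[u]_p .
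\]
Point 1 of Theorem \ref{model} and the local Sobolev embedding give $\delta\in(0,1)$ such that
\begin{equation}\label{second}
[P_{t^2}v]_q\lesssim t^{-1-\delta}\|v\|_q,\qquad t\ge1,\quad q\in\{p,p'\}.
\end{equation}

Put $\xi_\gamma=Du(y_\gamma)$ and $\ell_\gamma(w)=u(y_\gamma)+\xi_\gamma(w-\chi(y_\gamma))$. We transplant $u$ to $M$ by
\[
\II u=\sum_\gamma\phi_\gamma\;\ell_\gamma\circ\Psi .
\]

\begin{lem}\label{ansatz}
Let $u\in L^p(G)$ and $v\in L^{p'}(G)$ be smooth, with $\|u\|_{(p)}$ and $\|v\|_{(p')}$ finite. Then
\begin{gather}
\|\Delta\II u\|_p\lesssim[u]_p,\qquad\|\nabla\II u\|_p+\|\II u-Iu\|_p\lesssim\|u\|_{(p)},\label{a1}\\
|\langle\Delta\II u,\II v\rangle-\langle Hu,v\rangle|\lesssim\mathcal E:=[u]_p\|v\|_{(p')}+\|u\|_{(p)}[v]_{p'} .\label{a2}
\end{gather}
\end{lem}
\begin{proof}
The derivatives of $u$ along $[\g,\g]$ are bounded by $C|\nabla^2u|$. So Taylor's formula gives, for $y$ at bounded distance from $y_\gamma$,
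\begin{equation}\label{taylor}
|u(y)-\ell_\gamma(\chi(y))|+|Du(y)-\xi_\gamma|\lesssim u^*(\gamma).
\end{equation}
In particular $\|(\xi_\gamma)\|_{\ell^p}\lesssim\|u\|_{(p)}$.

Near the support of $\phi_\gamma$, the map $\Psi-\chi(y_\gamma)$ and its derivatives are bounded uniformly in $\gamma$. There we have
\[
\II u-\ell_\gamma\circ\Psi=\sum_{\gamma'}\phi_{\gamma'}\,(\ell_{\gamma'}-\ell_\gamma)\circ\Psi ,
\]
and by \eqref{taylor} this is $O(u^*(\gamma))$ in the $C^2$ norm. Since $\ell_\gamma\circ\Psi$ is harmonic, \eqref{a1} follows. The partial sums defining $\II u$ converge in $L^p$, together with their gradients and Laplacians. So $\II u$ is in the $L^p$ domain of $\Delta$, and we may integrate by parts.

Let $\zeta_\gamma=Dv(y_\gamma)$. The same local description gives
\[
\langle\nabla\II u,\nabla\II v\rangle=\sum_\gamma\fa_0(\xi_\gamma\tau_\gamma,\zeta_\gamma\tau_\gamma)+O(\mathcal E).
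\]
In a finite-dimensional orthogonal representation, a vector orthogonal to the invariant vectors is a sum of vectors $\sigma b_\sigma-b_\sigma$, where $\sigma$ runs over a finite generating set of $\Gamma$. Hence there are bilinear forms $b_\sigma$ with
\[
(\fa_0-\fa)(\xi,\zeta)=\sum_\sigma\big(b_\sigma(\xi\tau_\sigma,\zeta\tau_\sigma)-b_\sigma(\xi,\zeta)\big).
\]
After a shift of the index $\gamma$, the contribution of $\fa_0-\fa$ is
\[
\sum_{\sigma,\gamma}\big(b_\sigma(\xi_\gamma\tau_{\gamma\sigma},\zeta_\gamma\tau_{\gamma\sigma})-b_\sigma(\xi_{\gamma\sigma}\tau_{\gamma\sigma},\zeta_{\gamma\sigma}\tau_{\gamma\sigma})\big).
\]
This is $O(\mathcal E)$ by \eqref{taylor}. Finally, $\fa$ is invariant, and by \eqref{taylor} again,
\[
\sum_\gamma\fa(\xi_\gamma,\zeta_\gamma)=\int_G\fa(Du,Dv)+O(\mathcal E)=\langle Hu,v\rangle+O(\mathcal E).
\]
In the last step we used that the remaining fields in $H$ belong to $[\g,\g]$.
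\end{proof}\subsection{A reduction}
The estimate \eqref{a2} concerns test functions of the special form $\II v$. We now reduce arbitrary test functions to these.

\begin{lem}\label{consist}
Let $u$ be as above, let $s\ge1$, and let $\varphi,\nabla\varphi\in L^{p'}(M)$. Then
\[
|\langle\Delta\II u-IHu,\varphi\rangle|\lesssim\big(s[u]_p+s^{-\delta}\|u\|_{(p)}\big)\|\nabla\varphi\|_{p'} .
\]
\end{lem}
\begin{proof}
Assume $\|\nabla\varphi\|_{p'}=1$. Put $v_0=J\varphi$ and $v=P_{s^2}v_0$. By \eqref{pseudo}, \eqref{IJ} and Lemma \ref{size},
\[
\|v_0-P_rv_0\|_{p'}\lesssim\sqrt r,\qquad r\ge1 .
\]
We have $v=\sum_{k\ge0}P_{2^ks^2}(v_0-P_{2^ks^2}v_0)$, so \eqref{second} gives $[v]_{p'}\lesssim s^{-\delta}$. For $X$ in a basis of $\g$, Taylor's formula gives
\[
\|Xv\|_{p'}\le\|v(\cdot\exp X)-v\|_{p'}+\|X^2v\|_{p'}
\le2\|v-v_0\|_{p'}+\|Xv_0\|_{p'}+\|X^2v\|_{p'} .
\]
Thus $\|v\|_{(p')}\lesssim s$. With \eqref{IJ} and \eqref{a1}, it follows that $\|\varphi-\II v\|_{p'}\lesssim s$. Now write
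\begin{align*}
\langle\Delta\II u-IHu,\varphi\rangle&=\langle\Delta\II u,\varphi-\II v\rangle+\langle Hu,v-v_0\rangle\\
&\quad+\big(\langle\Delta\II u,\II v\rangle-\langle Hu,v\rangle\big).
\end{align*}
The first two terms are $O(s[u]_p)$, and the third is bounded by \eqref{a2}.
\end{proof}

\subsection{End of the proof}
Let $\|f\|_p=1$ and $t\ge1$. Put
\[
u_t=P_1(1+t^2H)^{-1}Jf=\int_0^\infty e^{-r}P_{1+rt^2}Jf\,dr .
\]
By \eqref{second} and point 2 of Theorem \ref{model},
\begin{equation}\label{ut}
[u_t]_p\lesssim t^{-1-\delta},\qquad\|u_t\|_{(p)}\lesssim t^{-1}.
\end{equation}
The error $w_t=\II u_t-R_tf$ equals $t^2R_t\rho_t$, where
\[
\rho_t=t^{-2}(\II u_t-Iu_t)+(\Delta\II u_t-IHu_t)+t^{-2}(IP_1Jf-f).
\]
We use \eqref{a1} for the first term and Lemma \ref{consist}, with $s=t^{\delta/2}$, for the second. For the third we use self-adjointness and $\|IP_1J\varphi-\varphi\|_{p'}\lesssim\|\nabla\varphi\|_{p'}$. With $\varepsilon=\delta^2/2$, this gives
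\begin{equation}\label{resid}
|\langle\rho_t,\varphi\rangle|\lesssim t^{-3}\|\varphi\|_{p'}+t^{-1-\varepsilon}\|\nabla\varphi\|_{p'} .
\end{equation}

Define
\[
N_q(t)=1+\sup_{1\le\sigma\le t}\sigma\|\nabla R_\sigma\|_{q\to q},
\]
which is finite by \eqref{local}. Let $F$ be a smooth compactly supported vector field with $\|F\|_{p'}=1$, and put $\varphi=t^2R_t\nabla^*F$. Then $\langle\nabla w_t,F\rangle=\langle\rho_t,\varphi\rangle$ and $\|\varphi\|_{p'}\le tN_p(t)$. Moreover,
\[
t^2R_t=R_1+2\int_1^t\sigma R_\sigma^2\,d\sigma ,
\]
and $\nabla R_1\nabla^*$ is bounded on $L^{p'}$ by \eqref{local}. Therefore $\|\nabla\varphi\|_{p'}\lesssim N_p(t)N_{p'}(t)\log(2t)$. From \eqref{resid} we conclude that
\begin{equation}\label{key}
\|\nabla w_t\|_p\lesssim t^{-1-\varepsilon}\log(2t)\,N_p(t)N_{p'}(t).
\end{equation}

Suppose first that $p\ge2$. Then $N_{p'}$ is bounded, by \eqref{smallq}. By \eqref{a1}, \eqref{ut} and \eqref{key},
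\[
t\|\nabla R_t\|_{p\to p}\le C+Ct^{-\varepsilon}\log(2t)\,N_p(t).
\]
For $t$ beyond some $t_0$, the coefficient of $N_p(t)$ is at most $1/2$. Hence $N_p(t)\le N_p(t_0)+C+\frac12N_p(t)$, and $N_p$ is bounded.

Thus $N_q$ is bounded for all $1<q<\infty$. For every $1<p<\infty$, \eqref{key} now gives
\[
\int_1^\infty\|\nabla w_t\|_p\,dt\le C .
\]
Put $U=\int_1^Tu_t\,dt$. By \eqref{ut}, $[U]_p\le C$. The functions $\int_1^Tz^{1/2}(1+t^2z)^{-1}dt$ are bounded on the right half-plane, uniformly in $T$. So Lemma \ref{calc} and point 2 of Theorem \ref{model} give $\|\nabla U\|_p\le C$. By \eqref{a1}, $\|\nabla\II U\|_p\le C$.

The function $(1+z)^{1/2}\int_0^1(1+t^2z)^{-1}dt$ is also bounded on the right half-plane. So $\nabla\int_0^1R_t\,dt$ is bounded on $L^p$, by \eqref{local} and Lemma \ref{calc}. Altogether,
\[
\Big\|\nabla\int_0^TR_tf\,dt\Big\|_p\le C\|f\|_p\qquad\text{for all }T\ge1 .
\]

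Take $f=\Delta^{1/2}f_0$ with $f_0\in C_0^\infty(M)$. The integral is then $\arctan(T\Delta^{1/2})f_0$, whose gradient tends to $\frac\pi2\nabla f_0$ in $L^2$. Fatou's lemma gives $(R_p)$. The opposite inequality in \eqref{equiv} follows from $(R_{p'})$ by the usual duality argument \cite{CD2}.\qed

\section{Case of a spectral gap}

We include the following known statement because the corollaries use it.

\begin{prop}\label{gap}
If $\Gamma$ is finite or non-amenable, then \eqref{equiv} holds on every $\Gamma$-space for all $1<p<\infty$.
\end{prop}
\begin{proof}
If $\Gamma$ is not amenable, $M$ satisfies a linear isoperimetric inequality, and the spectrum of $\Delta$ is bounded away from $0$ \cite{Br,Ka}. If $\Gamma$ is finite, the same spectral bound holds on functions of mean zero, and we may subtract the mean from $f$. By interpolation, $e^{-r\Delta}$ decays exponentially on $L^p$. Hence $\|f\|_p\lesssim\|\Delta^{1/2}f\|_p$, and \eqref{local} gives $(R_p)$. The opposite inequality follows by duality.
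\end{proof}

\end{document}
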